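# Large-degree asymptotics of the Gromov–Witten invariants of projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a complete large-degree asymptotic expansion for the primary Gromov–Witten invariants of $\mathbb P^n$, for every $n\ge2$ and every genus, when the incidence conditions occur in arbitrary positive proportions. The exponential rate is independent of the genus, and the leading constants are Witten–Kontsevich intersection numbers. Such expansions were known only for $n=2$. As a corollary we prove Zinger's conjecture on the growth of the numbers of rational space curves.

## 1. Introduction

Let $H$ be the hyperplane class of $\mathbb P^n$, $n\ge 2$. For $k=(k_2,\dots,k_n)$, let $N_{g,d}(k)$ be the genus $g$, degree $d$ Gromov–Witten invariant with $k_a$ insertions of $H^a$. It vanishes unless
$$\sum_{a=2}^n(a-1)k_a=(n+1)d+(n-3)(1-g).\tag{1.1}$$

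### Previous results

For $\mathbb P^2$, Di Francesco and Itzykson [DI] conjectured that $N_{g,d}/(3d-1+g)!\sim a_gb^dd^{(5g-7)/2}$. Tian and Wei [TW], following work of Zinger, proved this for $g\le1$. Guo, Tian and Xu [GTX] recently proved it for all $g$, and listed $\mathbb P^3$ among the cases left for future work.

For $n\ge3$, upper bounds and convergence theorems are known [Z1, Z2, CI, I, M]. To my knowledge, not even the existence of an exponential growth rate was known for mixed incidence conditions. Zinger conjectured it for rational curves in $\mathbb P^3$ [Z3, Conjecture 2.4], noting that the recursion for these numbers has negative coefficients. He also raised the question in higher genus and dimension. Tian and Wei [TW, §1] predicted full expansions along rays, with a rate independent of the genus.

### New results

Put
$$\Delta=\Big\{(\kappa_3,\dots,\kappa_n):\ \kappa_a>0,\ \sum_{a\ge3}(a-1)\kappa_a<n+1\Big\},$$
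$$\omega_g=\frac1{(3g)!}\int_{\overline{\mathcal M}_{g,3g+3}}\psi_1^2\cdots\psi_{3g}^2>0,\qquad c_g=\frac{\omega_g}{2^{(5g+1)/2}\,\Gamma\big(\frac{5g+1}2\big)}.$$
Thus $c_0=1/\sqrt{2\pi}$, $c_1=1/48$ and $c_2=7/(4320\sqrt{2\pi})$.

**Theorem 1.1.** For each $n\ge2$ there are real-analytic functions $S$ and $A>0$ on $\Delta$, with the Hessian $S''$ negative definite, such that the following holds for all $g\ge0$ and $J\ge1$. If $k$ satisfies (1.1) and $\kappa=(k_3/d,\dots,k_n/d)$, then as $d\to\infty$,
$$\frac{N_{g,d}(k)}{k_2!\cdots k_n!}=c_g\,A(\kappa)^{g-1}\det\Big(\frac{-S''(\kappa)}{2\pi}\Big)^{1/2}d^{\frac{5g-5-n}2}e^{dS(\kappa)}\Big(1+\sum_{j=1}^{J-1}\frac{a_{g,j}(\kappa)}{d^{j/2}}+O(d^{-J/2})\Big),$$
uniformly for $\kappa$ in compact subsets of $\Delta$. The $a_{g,j}$ are real-analytic, and $a_{0,j}=0$ for odd $j$.

For $n=2$, $\Delta$ is a point and we recover the known asymptotics. For $n\geq3$ the theorem shows in particular that these virtual counts are eventually positive. It also gives universal limits: for $\mathbb P^3$,
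$$N_{0,d}(k)N_{2,d}(k)/N_{1,d}(k)^2\to 28/(15\pi).$$

The theorem does not cover the boundary of $\Delta$. Zinger's conjecture includes one boundary direction, which we treat separately.

**Corollary 1.2 (Zinger's conjecture).** Let $N_d(p)$ be the number of rational curves of degree $d$ in $\mathbb P^3$ through $2d-p$ general points and $2p$ general lines. For all positive integers $\alpha,\beta$ with $\beta\le2\alpha$, the limit
$$\lim_{d\to\infty}\Big(\frac{N_{\alpha d}(\beta d)}{((2\alpha+\beta)d)!}\Big)^{1/d}$$
exists and lies in $(0,\infty)$.

### Method

Kim and Liu [KL] let the degree tend to infinity in a localization formula. Only the top-degree pure $\psi$-integrals survive, and a Laplace transform matches them with half-integer powers. They use this to deduce facts about $\psi$-integrals from a recursion for curve counts.

We use the same mechanism in the opposite direction, with Givental's graph sum as the localization formula (§8). For $\mathbb P^2$, this last step is also how [GTX] proceed. Our argument also resembles [KL] in extracting the large-degree part of a quadratic recursion, here WDVV (§4).

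The main work is to show that the genus zero potential has a square-root singularity and no competing one. For $n=2$ this follows from a single ODE with positive coefficients. Sections 3–7 replace that ODE.

Throughout, $C$ denotes a positive constant that may change from line to line.

## 2. The Frobenius structure

Let $V=H^*(\mathbb P^n;\mathbb C)$, with unit $\mathbf 1$ and Poincaré pairing $(\,,)$. Write $\tau=\sum_{a=0}^nt_aH^a$, $t=(t_2,\dots,t_n)$ and $q=e^{t_1}$. Set
$$Z_{g,d}(t)=\sum_kN_{g,d}(k)\prod_a\frac{t_a^{k_a}}{k_a!},\qquad \Phi=\sum_{d\ge1}Z_{0,d}(t)q^d,\qquad F=\frac16\int\tau^3+\Phi .$$
Subscripts on $F$ and $\Phi$ denote derivatives. The coefficients of $\Phi$ are nonnegative, because genus zero invariants of $\mathbb P^n$ are enumerative.

By [Z2, Theorem 1], $|N_{g,d}(k)|\le |k|!\,C^{d+|k|}$ with $C=C(n,g)$. Hence $\sum_dZ_{g,d}q^d$ converges when $|q|\,\|t\|^{n+1}$ is small, where $\|t\|=\max|t_a|^{1/(a-1)}$. Let $\mathcal D\subset V$ be the interior of the set where $\Phi$ converges absolutely. It contains $0$.

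The quantum product is defined by $(v\star v',v'')=F_{vv'v''}$. Define
$$(Wv,v')=F_{vv'},\qquad \mu H^a=(a-\tfrac n2)H^a,\qquad E=(n+1)H+\sum_{a=0}^n(1-a)t_aH^a,\qquad U=E\star .$$
The operators $W,U$ are self-adjoint and $\mu$ is skew-adjoint. From the definitions and (1.1),
$$\partial_vW=v\star,\qquad W\mathbf 1=\tau,\qquad U=(n+1)H\cup{}+W+[W,\mu],\tag{2.1}$$
$$UH^a=E\cup H^a+\sum_{c=1}^n(1+a+c-n)\Phi_{ac}H^{n-c}.\tag{2.2}$$

Suppose $U$ has distinct eigenvalues $u_0,\dots,u_n$. Let $f_i$ be orthonormal eigenvectors, let $\pi_i$ be the spectral projectors, and put $\eta_i=(f_i,\mathbf 1)$. Then $v\star f_i=\chi_i(v)f_i$, where the $\chi_i$ are the characters of $(V,\star)$. Pairing with $\mathbf 1$ gives $\eta_i\ne0$ and
$$\chi_i=\frac{(f_i,\cdot)}{\eta_i},\qquad F_{vv'v''}=\sum_i\frac{(f_i,v)(f_i,v')(f_i,v'')}{\eta_i}.\tag{2.3}$$
First-order perturbation theory applied to (2.1) gives $du_i=\chi_i$. So the $u_i$ are local coordinates, and
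$$\partial_{u_i}\tau=\eta_if_i,\quad \partial_{u_i}W=\pi_i,\quad \partial_{u_i}f_j=\gamma_{ij}f_i\ \ (j\ne i),\quad \partial_{u_i}f_i=-\sum_{j\ne i}\gamma_{ij}f_j,\tag{2.4}$$
where $\gamma_{ij}=\gamma_{ji}=(f_i,\mu f_j)/(u_j-u_i)$. At $\tau=0$ we have $\chi_j(H^a)=\zeta^{ja}$ and $u_j=(n+1)\zeta^j$, with $\zeta=e^{2\pi i/(n+1)}$.

## 3. The eigenvalues never collide

Let $\mathfrak B$ be the orbit of the exceptional collection $(\mathcal O,\dots,\mathcal O(n))$ under the braid group of mutations. We use three known results.

**(a)** Every collection in $\mathfrak B$ is strong and consists of vector bundles ([B]; see [P, §1]). So for adjacent members $\mathcal E,\mathcal E'$, the left mutation $(\mathcal L,\mathcal E)$ and the right mutation $(\mathcal E',\mathcal R)$ are given by exact sequences
$$0\to\mathcal L\to\operatorname{Hom}(\mathcal E,\mathcal E')\otimes\mathcal E\to\mathcal E'\to0,\qquad 0\to\mathcal E\to\operatorname{Hom}(\mathcal E,\mathcal E')^*\otimes\mathcal E'\to\mathcal R\to0.$$

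**(b)** Torsion-free sheaves on $\mathbb P^n$ with a fixed Hilbert polynomial and with maximal slope bounded above form a bounded family [HL, Theorem 3.3.7].

**(c)** Suppose the numbers $\operatorname{Im}(e^{-i\varphi}u_j)$ are distinct. Then the quantum connection has a distinguished ordered basis of flat sections, the asymptotically exponential basis, which is unique up to signs. Let $(\tau,\varphi)$ move with the $u_j$ remaining distinct. Then this basis changes, relative to parallel transport, by the mutations given by the braid of the points $e^{-i\varphi}u_j$. At $\tau=0$, the space of flat sections with its bilinear form is isometric to $K(\mathbb P^n)\otimes\mathbb C$ with the Euler form. Under this isometry the basis corresponds, up to signs, to a collection in $\mathfrak B$. See [D, Gu1] and [GGI, §§2, 4, 5].

**Lemma 3.1.** A nonempty product of left mutations cannot fix the $K$-classes of a collection in $\mathfrak B$, even up to signs.

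*Proof.* Write $\mathcal E\preceq\mathcal E'$ if $\mathcal E$ embeds in a direct sum of copies of $\mathcal E'$. This relation is transitive. It is also antisymmetric on exceptional bundles. Indeed, if $\mathcal E\preceq\mathcal E'\preceq\mathcal E$, some composite $\mathcal E\to\mathcal E'\to\mathcal E$ is nonzero, hence invertible, so $\mathcal E$ is a summand of the indecomposable bundle $\mathcal E'$.

By (a), a left mutation strictly lowers two entries of a collection in this order and leaves the others unchanged. So the iterates of the given product yield infinitely many distinct collections, whose maximal slopes are bounded above.

Suppose the product fixes the classes up to signs. The signs are $+$, since ranks are positive, so all the iterates have the same classes. By (b), their members form a bounded family. But a bounded family contains only finitely many rigid bundles, since each occurs on an open subset of a Noetherian parameter scheme. This is a contradiction. ∎

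**Proposition 3.2.** If $F$ extends holomorphically to a connected open set $\Omega\ni0$, then $U$ has distinct eigenvalues at every point of $\Omega$.

*Proof.* The discriminant of $U$ is nonzero at $0$. If it vanishes somewhere, take a small disc in $\Omega$ on which it vanishes only at the centre. After a ramified base change with parameter $s$, the eigenvalues are holomorphic on the disc, and
$$u_i-u_j=b_{ij}s^{m_{ij}}(1+O(s)),\qquad b_{ij}\ne0,\quad m_{ij}\ge0,$$
with some $m_{ij}>0$. Choose $\varphi$ so that no $e^{-i\varphi}b_{ij}$ is real, and let $s$ run around a small circle.

Project the resulting braid by $\operatorname{Im}(e^{-i\varphi}u)$. Strands with $m_{ij}=0$ never cross. For the other pairs, $\arg(u_i-u_j)$ increases strictly, by $2\pi m_{ij}$ in total. After a small perturbation, the braid is therefore a nonempty word whose crossings all have the same sign.

The loop is contractible in $\Omega$, so parallel transport around it is trivial. By (c), this braid and its inverse fix the classes of a collection in $\mathfrak B$ up to signs. This contradicts Lemma 3.1. ∎

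For $t\in(0,\infty)^{n-1}$ put $h(t)=\limsup_d\frac1d\log Z_{0,d}(t)$. This function is nondecreasing in each variable, and
$$h(\lambda t_2,\lambda^2t_3,\dots,\lambda^{n-1}t_n)=h(t)+(n+1)\log\lambda.\tag{3.1}$$

**Lemma 3.3.** The function $h(t)-(n+1)\log\|t\|$ is bounded.

*Proof.* The upper bound follows from §2. For the lower bound, fix $a\ge2$ and suppose that $\mathbb CH^a\subset\mathcal D$. By Proposition 3.2, the $u_j$ are then entire functions of $t_a$ that never coincide. By Picard's theorem, each ratio $(u_j-u_0)/(u_1-u_0)$ is constant. Differentiating at $0$ shows that the vector $(\zeta^{ja})_j$ is a linear combination of $(1)_j$ and $(\zeta^j)_j$, which is false.

So $s_aH^a\notin\mathcal D$ for some $s_a>0$. Hence $h(t)\ge0$ whenever $t_a>s_a$. Now apply (3.1). ∎

Monotonicity and (3.1) now show that $h$ is continuous. Where all of $t_2,\dots,t_n$ are nonzero, $\mathcal D$ is given by $\operatorname{Re}t_1+h(|t|)<0$, with $|t|=(|t_2|,\dots,|t_n|)$.

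## 4. A priori bounds

Let $\tau\in\mathcal D$ be real, with $t_a\ge0$ for $a\ge2$. The matrices $H^a\star$ are nonnegative. The matrix $H\star$ is irreducible, because $\Phi_{1nn}\ge q$. Its Perron–Frobenius left eigenvector, normalized to take the value $1$ on $\mathbf 1$, is a character, which we label $\chi_0$.

The number $p_a=\chi_0(H^a)>0$ is the spectral radius of $H^a\star$. Thus
$$|\chi_j(H^a)|\le p_a\quad\text{for all }j,a.\tag{4.1}$$
The set of such $\tau$ is connected, and on it $U$ is real with simple spectrum. Comparing with $\tau=0$, we get
$$u_j\notin[u_0,\infty)\quad\text{for }j\ge1.\tag{4.2}$$

Call $\tau$ *positive* if it is real and $t_a>0$ for all $a\ge2$. At such points of $\mathcal D$ put
$$\xi=\chi_0/p_1,\qquad \xi_a=\xi(H^a),\qquad x_1=d,\qquad x_a=k_a/t_a\quad(a\ge2),$$
with $\xi_a=0$ for $a>n$. Let $\phi_{d,k}$ denote the $(d,k)$-term of $\Phi$. The derivative $\partial_{t_a}$ multiplies it by $x_a$.

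**Proposition 4.1.** Let $K$ be a compact set of positive points. On $K\cap\mathcal D$, the matrix $W$ and all the $\xi_a$ are bounded, $\xi_{n-1}$ and $\xi_n$ are at least $1/C$, and
$$\sum_{d,k}d\,(x_a-\xi_ad)^2\phi_{d,k}\le C\qquad(2\le a\le n).\tag{4.3}$$

*Proof.* For $1\le c\le n$, let $\nu_c$ be the positive measure on pairs $(d,k)$ whose masses are the terms of the series $\xi_{n-c}\Phi_c$. Here $k$ is the exponent of $t$ after differentiation. Let $\nu=\sum_c\nu_c$, and write $\nu(\cdot)$ for integration. On the support of $\nu_c$,
$$\sum_{a\ge2}(a-1)k_a=(n+1)d+n-2-c.\tag{4.4}$$
In particular $x_a\le Cd$. Applying $\chi_0$ to $H^a\star H^b$ gives
$$\sum_{c=1}^n\xi_{n-c}\Phi_{abc}=p_1\xi_a\xi_b-\xi_{a+b}\qquad(a,b\ge1).\tag{4.5}$$
The left side equals $\nu(x_ax_b)$, minus $\nu(x_a)/t_a$ if $a=b\ge2$.

*Step 1: $\xi$ is bounded.* We have $p_1p_a\ge p_{a+1}$ for $a<n$ and $p_1p_n\ge q$. So $p_1^{n+1}\ge q$, and $\xi_0\le C$. By (4.5), $\nu(d^2)\le p_1$, and hence $p_1\xi_a^2\le\xi_{2a}+Cp_1$. Choosing $a\geq1$ with $\xi_a$ maximal proves the claim.

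*Step 2: concentration.* Put $M=\nu(d)$. The terms of (4.5) containing $p_1$ cancel in the combination
$$\nu\big((x_a-\xi_ad)^2\big)=\nu(x_a)/t_a-\xi_{2a}+2\xi_a\xi_{a+1}-\xi_a^2\xi_2\le C(1+M).\tag{4.6}$$

*Step 3: $M$ is bounded.* Suppose $M\to\infty$ along a sequence in $K\cap\mathcal D$. For each $L$ we have $\nu(1)\le C_L+M/L$, so $\nu(1)=o(M)$. By (4.6) and Cauchy–Schwarz,
$$\nu(|x_a-\xi_ad|)=o(M).$$
Applying $\xi$ to (2.2) gives
$$u_0\xi_a=\xi(E\cup H^a)+\sum_c(1+a+c-n)\,\nu_c(x_a).\tag{4.7}$$
Subtract $\xi_a$ times the same equation for $a=1$:
$$0=O(1)+\sum_c(1+a+c-n)\,\nu_c(x_a-\xi_ad)+(a-1)\xi_aM.$$
Hence $\xi_a\to0$ and $\nu(x_a)=o(M)$ for all $a\ge2$. Integrating (4.4) now gives $M=o(M)$, a contradiction.

*Step 4: conclusion.* By (4.7) with $a=1$, $u_0$ is bounded. The cases $a=n$ and $a=n-1$ give
$$(u_0-t_0)\xi_n\ge n\,\Phi_{n-1,n}\ge nqt_2,\qquad (u_0-t_0)\xi_{n-1}\ge(n+1)\xi_n.$$
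Here we used $\langle H^2,H^{n-1},H^n\rangle_{0,1}=1$. So $\xi_n,\xi_{n-1}\ge1/C$.

Since $\nu_1$ has masses $\xi_{n-1}d\,\phi_{d,k}$, we get $\Phi_{11}\le CM$, which bounds $W$. In the same way (4.6) gives (4.3). ∎

## 5. The singularity at positive points

Fix $r\in(0,\infty)^{n-1}$. Let
$$\tau_*=-h(r)H+\sum_{a\geq 2}r_aH^a\in\partial\mathcal D,\qquad \tau_\epsilon=\tau_*-\epsilon H.$$
We show that the map $u\mapsto\tau$ has a fold over $\tau_*$. For $\mathbb P^2$, the link between the singularity and this change of coordinates goes back to Guzzetti [Gu2].

**Proposition 5.1.** The function $h$ extends holomorphically near $r$. Put $\sigma=(-h(t)-t_1)^{1/2}$. Near $\tau_*$, the quantities $W,u_j,f_j$ are holomorphic functions of $(t_0,\sigma,t)$, and the following hold.

1. At $\tau_*$ the $u_j$ are distinct, and $\eta_j\ne0$ for $j\ge1$.
2. Let $T(t)$ and $b(t)$ be the restrictions of $\sum_{j\ge1}\gamma_{0j}\eta_j$ and $(f_0,H)$ to $\sigma=0$. Both are positive at $r$, and $\eta_0=(2Tb)^{1/2}\sigma+O(\sigma^2)$.
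3. At $\tau_*$, the covector $\xi=(f_0,\cdot)/b$ equals $dt_1+dh$, and $\xi_n>0$.

*Proof.* *Step 1: the eigenvalues stay apart.* Let $K$ be a small box of positive points centred at $\tau_*$. On $K\cap\mathcal D$ consider the vector field $Y=\sum_{c=0}^n\xi_{n-c}H^c$ dual to $\xi$. It is a positive multiple of $\partial_{u_0}$. We take $f_0$ to be a positive multiple of $Y$.

By Proposition 4.1, the components of $Y$ are positive and bounded, and its $t_1$-component is at least $1/C$. Flow backwards along $Y$ from $\tau_\epsilon$ for a fixed short time. All coordinates decrease, so the trajectory stays in $K\cap\mathcal D$. It ends in a compact set $K'\subset\mathcal D$ independent of $\epsilon$.

Going forward from $K'$, the value $u_0$ increases and the other $u_j$ are constant. By Proposition 3.2 and (4.2) on $K'$, the gaps $|u_i-u_j|$ are bounded below on all these trajectories. Since $U$ is bounded, so are the $\pi_j$, $f_j$ and $\gamma_{ij}$. The $f_j$ are also bounded away from $0$, since $(f_j,f_j)=1$.

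Now (2.3) and (4.1) give $\eta_0\le C|\eta_j|$. As $\partial_{u_0}\eta_j=\gamma_{0j}\eta_0$ for $j\ge1$, we get $|\partial_{u_0}\log\eta_j|\le C$. Since $u_0$ is bounded,
$$|\eta_j(\tau_\epsilon)|\ge1/C\qquad(j\ge1).$$

*Step 2: continuation in the coordinates $u$.* By monotone convergence, $W(\tau_\epsilon)$ tends to a limit $W_*$ as $\epsilon\to0$. By Step 1, the corresponding $U$ has distinct eigenvalues. Denote their tuple by $u_*$.

By (2.1), $\pi_i$ is a holomorphic function of the matrix $W$ near $W_*$. So the equations $\partial_{u_i}W=\pi_i$ are autonomous holomorphic ODEs. Composing their flows extends $W$, as a function of $u$, to a polydisc about $u(\tau_\epsilon)$ whose radius is independent of small $\epsilon$. Thus $W$, $\tau=W\mathbf 1$ and the $f_j$ are holomorphic near $u_*$, and (2.4) persists.

The Jacobian of $u\mapsto\tau$ is $\eta_0$ times a unit. If $\eta_0(u_*)\ne0$, then $\Phi_{11}$ would be regular at $\tau_*$, contrary to Pringsheim's theorem. So $\eta_0(u_*)=0$.

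Since $f_0=(f_0,H)Y$ and $Y$ is bounded, $(f_0,H)>0$ at $u_*$. So $\xi$ has a limit along $\tau_\epsilon$, which we again call $\xi$. It satisfies $\xi_0=0$ and $\xi_n>0$.

*Step 3: the zero of $\eta_0$ is simple.* Put $s=u_{*,0}-u_0(\tau_\epsilon)$. We have $ds/d\epsilon=p_1\asymp1/\eta_0\to\infty$, so $\epsilon=o(s)$. For $j\ge1$ the character $\chi_j$ is bounded, so $u_j(\tau_\epsilon)-u_{*,j}=O(\epsilon)$.

Let $f'=\partial_{u_0}f_0(u_*)$ and $T=-(f',\mathbf 1)=\sum_{j\ge1}\gamma_{0j}\eta_j$. Then
$$\eta_0(\tau_\epsilon)=Ts+O(s^2+\epsilon).$$
In particular $T\ge0$.

Suppose $T=0$. Then $d\epsilon/ds=O(s^2+\epsilon)$. Hence $\epsilon=O(s^3)$ and $\eta_0=O(s^2)$.

Since $\xi_n>0$, the $\mathbf 1$-component of $f_0$ is nonzero, so $\mu f_0\ne0$. As $(f_0,\mu f_0)=0$, it follows from (2.4) that $f'$ is a nonzero element of the nondegenerate space $f_0^\perp$. This space is spanned by $\mathbf 1$ and the vectors $H^a-\xi_aH$, $a\geq 2$. Since $(f',\mathbf 1)=0$, some $v=H^a-\xi_aH$ has $(f',v)\ne0$.

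Then $|(f_0,v)|\asymp s$ at $\tau_\epsilon$, and (2.3) gives
$$\Phi_{111}\asymp1/\eta_0,\qquad|\Phi_{11v}|\asymp s/\eta_0.$$
Therefore $\Phi_{11v}^2\ge\Phi_{111}/C$.

On the other hand, (4.3) holds at $\tau_*$ by Fatou's lemma. For every $L$, Cauchy–Schwarz gives
$$|\Phi_{11v}(\tau_\epsilon)|\le C_L+\Phi_{111}(\tau_\epsilon)^{1/2}\Big(\sum_{d>L,\,k}d\,(x_a-\xi_ad)^2\phi_{d,k}(\tau_*)\Big)^{1/2}.$$
So $\Phi_{11v}^2=o(\Phi_{111})$, a contradiction. Hence $T>0$.

*Step 4: the fold.* At $u_*$, the differential $d\tau$ has kernel $\mathbb C\partial_{u_0}$ and image $f_0^\perp$, which does not contain $H$. By Step 3, $(t_0,\eta_0,t)$ are therefore local coordinates. In them, $\partial t_1/\partial\eta_0$ is $\eta_0$ times a unit. So
$$t_1=-\tilde h(t)-\sigma^2,$$
where $\tilde h$ is holomorphic and $\sigma$ is $\eta_0$ times a unit. We choose $\sigma>0$ at $\tau_\epsilon$. The functions $\tilde h,T,b$ do not depend on $t_0$, because $\sum_i\partial_{u_i}=\partial_{t_0}$ annihilates every $f_j$.

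For real $t$ near $r$, this continues $\Phi_{11}$ from the left to a disc of fixed radius about $-\tilde h(t)$, slit to the right. The centre is the only obstruction to continuation inside the disc, and it is a true singularity by (2.3). By continuity $-h(t)$ lies in this disc, and by Pringsheim's theorem it is the first singularity on the real axis. So $\tilde h=h$.

The tangent space of $\{t_1+h=0\}$ at $\tau_*$ is $f_0^\perp$, which gives (3). Finally, $\partial_{t_1}=\sum_j\chi_j(H)\partial_{u_j}$ gives $\partial_{t_1}(\eta_0^2)=-2Tb+O(\eta_0)$, which gives (2). ∎

## 6. Rotating the incidence variables

For $t\in(\mathbb C^*)^{n-1}$ put
$$\varrho(t)=\sum_{a=3}^n\operatorname{dist}\big(\arg t_a-(a-1)\arg t_2,\ 2\pi\mathbb Z\big)^2.$$

**Proposition 6.1.** Uniformly for $|t|$ in compact subsets of $(0,\infty)^{n-1}$,
$$|Z_{0,d}(t)|\le C\exp\big(d\,h(|t|)-d\,\varrho(t)/C\big).$$

Without the term $\varrho$, this follows from the boundedness of $W$ in Proposition 4.1. That settles $n=2$, so let $n\ge3$. For $s=(s_2,\dots,s_n)$ define polynomials $P_m$ by
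$$\sum_mP_m(s)X^m=\exp\Big(\sum_as_aX^{a-1}\Big).$$

**Lemma 6.2.** There is a polynomial $Q_d(t',s,z_1,\dots,z_{n-1})$ with nonnegative coefficients such that
$$Z_{0,d}(t'+s)=Q_d\big(t',s,P_1(s),\dots,P_{n-1}(s)\big),$$
and every monomial of $Q_d$ satisfies $\deg_{s_n}\le2\deg_z$.

For example, if $n=3$ and $t'=0$, the proof gives $Q_1=z_1(s_2^3/24+s_2s_3/6)+z_2(s_2^2/12+s_3/2)$.

*Proof.* Fix a hyperplane $\Pi$. Let $G(t,y)$ be the exponential generating function of rational curves not contained in $\Pi$, with all points of contact with $\Pi$ marked. The variable $t_a$ records incidence with a general linear space of codimension $a$. The variable $y_{w,m}$, for $w\ge1$ and $0\le m<n$, records a contact of order $w$ on a general linear space of codimension $m$ in $\Pi$. Setting $y_{1,0}=q$ and all other $y_{w,m}=0$ gives $\Phi$.

Vakil's recursion ([V]; also [Ga, §2]) describes what happens when one linear space is specialized into $\Pi$. In generating function form it reads
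$$\partial_{t_a}G=\sum_{w,m}w\,y_{w,m}\frac{\partial G}{\partial y_{w,m+a-1}}+B_a\Big(t,y,\frac{\partial G}{\partial y}\Big),\tag{6.1}$$
where
$$B_a(t,y,y^*)=\sum_{e\ge1,\ l\ge0}\frac1{l!}\Big[\langle H^{a-1},\alpha^{\otimes l}\rangle^\Pi_{0,e}\Big]_e,\qquad \alpha=\sum_{c\ge2}t_cH^c+\sum_{w,m}\big(y_{w,m}H^m+w\,y^*_{w,m}H^{n-1-m}\big).$$
Here $y_{w,m}$ has weight $w$, $y^*_{w,m}$ has weight $-w$, and $[\,\cdot\,]_e$ is the part of weight $e$. The first sum in (6.1) is the contribution of a contracted component in $\Pi$.

The series $B_a$ has nonnegative coefficients. It does not involve $t_n$, since $H^n|_\Pi=0$. By the fundamental class axiom, it involves no $y_{w,0}$.

We integrate (6.1) along the path $t_a(\ell)=t'_a+(1-\ell^{a-1})s_a$, $0\le\ell\le1$. For $\ell\le\ell'$, let $K_{\ell,\ell'}$ be the linear map that multiplies $\sum_my_{w,m}X^m\in\mathbb C[X]/(X^n)$ by
$$\exp\Big(w\sum_a(\ell'^{\,a-1}-\ell^{a-1})s_aX^{a-1}\Big).$$
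Write $G_\ell=G(t(\ell),\cdot)$. Differentiating $G_{\ell'}(K_{\ell,\ell'}y)$ in $\ell'$ gives
$$G_\ell(y)=G_1(K_{\ell,1}y)+\int_\ell^1\sum_a(a-1)\ell'^{\,a-2}s_a\,B_a\big(t(\ell'),y',\partial_yG_{\ell'}(y')\big)\Big|_{y'=K_{\ell,\ell'}y}\,d\ell'.$$

Iterate this identity. Since $e\ge1$, the iteration terminates in each degree. It expresses $G(t'+s,y)$ as a sum over trees with nonnegative coefficients, similar to the floor diagrams of [BM]:

- An *inner* vertex $v$ has a time $\ell_v$, which is integrated over. It carries a monomial of some $(a-1)\ell_v^{a-2}s_aB_a(t(\ell_v),y,y^*)$.
- A *terminal* vertex has time $1$ and carries a monomial of $G(t',y)$.
- Each factor $y^*_{w,m}$ at a vertex $v$ is joined by an edge of weight $w$ to a factor $y_{w,m'}$ at a later vertex $v'$. The pair is replaced by the corresponding entry of $K_{\ell_v,\ell_{v'}}$.
- Each remaining factor $y_{w,m}$ at $v$, called a *leg*, is replaced by $(K_{0,\ell_v}y)_{w,m}$.

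Now set $y_{1,0}=q$ and the other $y_{w,m}$ equal to zero. Every leg then has $w=1$ and contributes $q\,\ell_v^mP_m(s)$. Define $Q_d$ by writing $z_m$ in place of $P_m(s)$ on the legs with $m\ge1$, and taking the coefficient of $q^d$.

Consider a tree with $I$ inner vertices, $L$ legs at inner vertices, and $I'$ edges ending at terminal vertices. Those $L$ legs have $m\ge1$, so $\deg_z\ge L$. Summing the weights of the inner vertices gives $L\ge I+I'$. At most $I$ edges join two inner vertices, since these edges form a forest.

Each inner vertex contributes at most one factor $s_n$. So does each edge, since $X^{2n-2}=0$. Hence $\deg_{s_n}\le2I+I'\le2L$. ∎

*Proof of Proposition 6.1.* Put $r=|t|$. For a small fixed $\varepsilon>0$, write $t=t'+s$ with $s_n=t_n$ and $s_a=\varepsilon t_a$ for $a<n$.

The polynomial $P_{n-1}$ has nonnegative coefficients and contains each monomial $s_2^{n-a}s_a$. So for every sufficiently large constant $C$,
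$$|P_{n-1}(s)|\le e^{-3\delta}P_{n-1}(|s|),\qquad\text{where }\delta=\varrho(t)/C.$$
Put $\tilde s_n=e^{-\delta}|s_n|$, and $\tilde s_a=e^{2\delta}|s_a|$ for $a<n$. Then
$$P_m(\tilde s)\ge e^{2\delta}|P_m(s)|\qquad(1\le m\le n-1).$$
For $m<n-1$ this holds because $P_m$ has no constant term and does not involve $s_n$. For $m=n-1$ it follows from $P_{n-1}(\tilde s)\ge e^{-\delta}P_{n-1}(|s|)$.

Comparing the monomials of $Q_d$ one at a time, and using $\deg_{s_n}\le2\deg_z$, we obtain
$$|Z_{0,d}(t)|\le Z_{0,d}(|t'|+\tilde s)\le Ce^{d\,h(|t'|+\tilde s)}.$$
By Proposition 5.1(3),
$$h(|t'|+\tilde s)=h(r)-\delta\Big(r_n\xi_n-2\varepsilon\sum_{a=2}^{n-1}r_a\xi_a\Big)+O(\delta^2).$$
Since $\xi_n>0$, it suffices to take first $\varepsilon$ small and then $C$ large. ∎

## 7. Rotating the degree variable

**Proposition 7.1.** If $\vartheta\in\mathbb R\setminus2\pi\mathbb Z$, then $F$ extends holomorphically to a neighbourhood of $\tau'=\tau_*+i\vartheta H$.

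*Proof.* We show that $\partial\mathcal D$ is noncharacteristic at $\tau'$ for one of the WDVV equations, and then argue as in Zerner's extension theorem [Ze].

By Proposition 5.1, the sum of the series $\Phi_{11}$ is continuous on the positive part of $\partial\mathcal D$. By Dini's theorem, the series converges locally uniformly there. Hence $W$ is continuous on $\overline{\mathcal D}$ near $\tau'$.

*Step 1: a nonvanishing coefficient.* Take $\xi$, $E$ and the measures $\nu_c$ at $\tau_*$. We have $\xi\circ U(\tau_*)=u_0\xi$ and $\xi_0=0$. So $\xi(E)=0$ and $\nu_n=0$. Put
$$v=\sum_av^aH^a=-E+(n-2)\big(H^n/\xi_n-H\big)\in\ker\xi.$$
Then $\xi(U(\tau_*)v)=0$, and (2.2) gives
$$\xi(U(\tau')v)=\sum_{c=1}^{n-1}\nu_c\big((e^{id\vartheta}-1)w_c\big),\qquad w_c=\sum_{a\ge1}(1+a+c-n)v^ax_a.$$
Let $m=2+c-n$, so that $3-n\le m\le1$. By (4.4), on the support of $\nu_c$,
$$w_c=\sum_{a\geq2}(a-1)^2k_a-m^2+(n-2)\Big(\frac{(1+c)x_n}{\xi_n}-md\Big)\ge\big(n+1-(n-2)m\big)d-m-m^2.$$
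The right side equals $3d-2$ if $m=1$, and it is at least $n+1$ if $m\le0$. So $w_c>0$. The measure $\nu_{n-1}$ has positive mass at $d=1$. Therefore
$$\operatorname{Re}\xi(U(\tau')v)<0.$$

*Step 2: extension.* Use coordinates $\tau=\tau'+xH+y$ with $y\in\ker\xi$. Associativity gives $F_{Uv,H,H}=F_{v,UH,H}$, that is,
$$\xi(Uv)\,F_{xxx}=F_{v,UH,H}-F_{Uv-\xi(Uv)H,\,H,\,H}.$$
The right side is linear in the $y$-derivatives of $W$, with coefficients that are affine in $W$ by (2.1). Every third derivative of $F$ other than $F_{xxx}$ is itself a $y$-derivative of an entry of $W$. By Step 1, therefore,
$$\partial_xW=\sum_jL_j(W)\,\partial_{y_j}W,$$
where the linear maps $L_j$ depend holomorphically on $W$ near $W(\tau')$.

This system is invariant under translations and dilations of $(x,y)$. The majorant form of the Cauchy–Kovalevskaya theorem thus gives $\delta,\lambda>0$ with the following property. For any $\rho>0$, holomorphic Cauchy data on $\{x=x_0,\ |y|<\rho\}$ that stay within $\delta$ of $W(\tau')$ have a solution on $\{|x-x_0|,|y|<\lambda\rho\}$.

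By Proposition 5.1(3), $\mathcal D$ is given near $\tau'$ by $\operatorname{Re}x+O(|x|^2+|y|^2)<0$. Take $x_0=-\epsilon$ and $\rho=2\epsilon/\lambda$. For small $\epsilon$ the initial set lies in $\mathcal D$, and by continuity the data are within $\delta$ of $W(\tau')$. The solution extends $W$, and hence $F$, to a neighbourhood of $\tau'$. ∎

## 8. Proofs of the main results

### The graph sum

We recall the Givental–Teleman formula [Gi, Te], in the conventions of [PPZ]. Where $U$ has simple spectrum, there is a unique series $R(z)=1+R_1z+\cdots$ with $[R_{l+1},U]=(l+\mu)R_l$. Its coefficients are holomorphic in $U$, and $(f_i,R_1f_j)=\gamma_{ij}$ for $i\ne j$. Put
$$\mathsf T_i(z)=z\,\big(f_i,\mathbf 1-R(z)^{-1}\mathbf 1\big)=(f_i,R_1\mathbf 1)z^2+O(z^3).$$

Let $\Psi_g=\text{const}+\sum_dd^3Z_{g,d}(t)q^d$ be the third $t_1$-derivative of the genus $g$ potential. Near $\tau=0$, it is a finite sum over stable graphs of genus $g$ with three legs, with vertices labelled by $0,\dots,n$ and with weights $1/|\mathrm{Aut}|$. Legs carry $R(\psi)^{-1}H$. Edges carry $(1-R(\psi)^{-1}R(\psi')^{-\mathsf t})/(\psi+\psi')$, written in the basis $f_i$. A vertex with label $i$, genus $g_v$ and valence $n_v$ sends a monomial $\psi^l$ in its incident cotangent classes to
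$$\sum_{m\ge0}\frac{\eta_i^{\,2-2g_v-n_v-m}}{m!}\int_{\overline{\mathcal M}_{g_v,n_v+m}}\psi^l\prod_{j=1}^m\mathsf T_i(\psi_{n_v+j}).\tag{8.1}$$

The total does not depend on the order or the signs of the $f_i$. By Proposition 3.2, it follows that

> $(\ast)$ $\Psi_g$ extends holomorphically to every connected open set $\Omega\ni0$ to which $F$ extends.

**Proposition 8.1.** Let $r\in(0,\infty)^{n-1}$ and put $\mathcal A=(T/b^5)^{1/2}$. Uniformly for $t$ in a complex neighbourhood of $r$,
$$Z_{g,d}(t)=c_g\,\mathcal A(t)^{g-1}d^{\frac{5g-7}2}e^{dh(t)}\Big(1+\sum_{j=1}^{J-1}\alpha_{g,j}(t)d^{-j/2}+O(d^{-J/2})\Big).$$
The $\alpha_{g,j}$ are holomorphic, and $\alpha_{0,j}=0$ for odd $j$.

*Proof.* By Proposition 5.1, every ingredient of the graph sum is holomorphic in $(\sigma,t)$, except for the negative powers of $\eta_0$.

In (8.1), dimension forces $m\le3g_v-3+n_v$. So a vertex has a pole of order at most $5g_v-5+2n_v$, and no pole unless its label is $0$. Summing over the vertices, a graph with $e$ edges has a pole of order at most $5g+1-e$.

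Order $5g+1$ therefore arises only from the one-vertex graph without edges, with label $0$ and $m=3g$. In that term each $\mathsf T_0$ contributes its $\psi^2$ coefficient, which equals $T$ at $\sigma=0$. As in [KL], only a top-degree pure $\psi$-integral survives:
$$\Psi_g=\omega_g\,b^3\,T^{3g}(2Tb)^{-\frac{5g+1}2}\sigma^{-5g-1}\big(1+O(\sigma)\big),\tag{8.2}$$
and $\sigma^{5g+1}\Psi_g$ is holomorphic in $(\sigma,t)$.

By Propositions 5.1 and 7.1, compactness and $(\ast)$, there is $\delta>0$ with the following property. For $t$ close to $r$, $\Psi_g$ is holomorphic in the half-plane $\operatorname{Re}t_1<-h(r)+\delta$, outside the rays $-h(t)+2\pi i\mathbb Z+[0,\infty)$.

Deform Cauchy's integral for $d^3Z_{g,d}$ to a Hankel contour around one ray [FS, Chapter VI]. By Hankel's formula, which inverts the Laplace transform, a term $\sigma^{-2\alpha}$ contributes $e^{dh(t)}d^{\alpha-1}/\Gamma(\alpha)$. The remainders are uniform in $t$.

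Applying this to (8.2) gives the expansion. For $g=0$ the terms with odd $j$ come from nonnegative even powers of $\sigma$, so they vanish. ∎

### Proof of Theorem 1.1

For $n=2$, take $t_2=1$ in Proposition 8.1. Now let $n\ge3$. For $x\in\mathbb R^{n-2}$ put $\mathfrak h(x)=h(1,e^{x_3},\dots,e^{x_n})$.

Comparing Proposition 8.1 for $g=0$ with Proposition 6.1 gives, for small real $\theta$,
$$\operatorname{Re}\mathfrak h(x+i\theta)\le\mathfrak h(x)-|\theta|^2/C.$$
So $\mathfrak h''$ is positive definite. By Lemma 3.3,
$$\mathfrak h(x)=(n+1)\max\Big(0,\frac{x_3}2,\dots,\frac{x_n}{n-1}\Big)+O(1).$$
For $\kappa\in\Delta$, the function $\mathfrak h(x)-\kappa\cdot x$ therefore tends to $+\infty$ at infinity. It has a unique minimum point $x(\kappa)$, which depends analytically on $\kappa$. Define
$$S(\kappa)=\min_x\big(\mathfrak h(x)-\kappa\cdot x\big),\qquad A(\kappa)=\mathcal A(1,e^{x(\kappa)}).$$
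Then $S''(\kappa)=-\mathfrak h''(x(\kappa))^{-1}$.

Since $k_2$ is determined by (1.1), Cauchy's formula with $x=x(\kappa)$ gives
$$\frac{N_{g,d}(k)}{k_2!\cdots k_n!}=\frac1{(2\pi)^{n-2}}\int_{[-\pi,\pi]^{n-2}}Z_{g,d}(1,e^{x+i\theta})\,e^{-d\kappa\cdot(x+i\theta)}\,d\theta.$$

By Proposition 6.1, $F$ is holomorphic where $\operatorname{Re}t_1<-h(|t|)+\varrho(t)/C$, for $|t|$ in a given relatively compact open set. By $(\ast)$, so is $\Psi_g$. Cauchy's estimate in $q$ then shows that, for fixed $\epsilon>0$, the region $|\theta|\ge\epsilon$ contributes $O(e^{d(S(\kappa)-\delta)})$ for some $\delta>0$.

On $|\theta|<\epsilon$, insert Proposition 8.1. The phase $\mathfrak h(x+i\theta)-\kappa\cdot(x+i\theta)$ has a nondegenerate critical point at $\theta=0$, where its real part has a strict maximum. Laplace's method gives the factor
$$e^{dS(\kappa)}(2\pi d)^{-(n-2)/2}\det\mathfrak h''(x)^{-1/2},$$
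with corrections in integer powers of $1/d$ whose coefficients are analytic in $\kappa$. All the estimates are locally uniform in $\kappa$. This is the stated expansion. ∎

### Proof of Corollary 1.2

If $\beta<2\alpha$, apply Theorem 1.1 in degree $\alpha d$, with $k_2=2\beta d$ and $k_3=(2\alpha-\beta)d$. By Stirling's formula, the limit is
$$e^{\alpha S(2-\beta/\alpha)}\,\frac{(2\beta)^{2\beta}(2\alpha-\beta)^{2\alpha-\beta}}{(2\alpha+\beta)^{2\alpha+\beta}}.$$

For $\beta=2\alpha$, it suffices to show that $s_d=\frac1d\log\big(N_{0,d}(4d,0)/(4d)!\big)$ converges to $S_0=\inf\mathfrak h$, which is finite by Lemma 3.3. Since $N_{0,d}(4d,0)/(4d)!\le Z_{0,d}(1,e^x)$ for every $x$, we have $\limsup s_d\le S_0$.

For the lower bound we combine the Khovanskii–Teissier inequality [L, §1.6] with the symmetry of the markings, a device used for $\psi$-integrals in [S]. The classes $H_i=\mathrm{ev}_i^*H$ are nef on the irreducible projective variety $\overline M_{0,m}(\mathbb P^3,d)$. So for a codimension two complementary product $\Theta=H_1H_2\prod_{i\ge3}H_i^{a_i}$, that is, one of degree $4d+m-2$,
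$$(H_1H_2\Theta)^2\ge(H_1^2\Theta)(H_2^2\Theta).$$
By symmetry and the divisor axiom, this says
$$N_{0,d}(k_2+2,k_3)\ge d\,N_{0,d}(k_2,k_3+1).$$
Applying it $j=\lfloor\kappa d\rfloor$ times gives
$$\frac{N_{0,d}(4d,0)}{(4d)!}\ge\frac{j!}{(16d)^j}\cdot\frac{N_{0,d}(4d-2j,j)}{(4d-2j)!\,j!}.$$
By Theorem 1.1, $\liminf s_d\ge S(\kappa)+\kappa\log\big(\kappa/(16e)\big)$.

For $0<\kappa<\mathfrak h'(0)$ we have $x(\kappa)<0$, and so $S(\kappa)\ge S_0$. Letting $\kappa\to0$ gives $\liminf s_d\ge S_0$. ∎
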